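\documentclass[a4paper,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\vt}{\vec\theta}
\DeclareMathOperator{\arctanh}{arctanh}

\begin{document}

\title[Complete convex surfaces in Minkowski space]{Complete convex surfaces with prescribed curvature in (2+1)-Minkowski space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an entire surface of constant curvature $K<0$ in $(2+1)$-dimensional Minkowski space is complete if and only if an explicit series, built from the difference quotients of its support function at infinity, diverges at every point where that function is finite. This classifies all isometric immersions of the hyperbolic plane into Minkowski space, with no assumption on the shape operator. For an incomplete surface, the points where the series converges correspond bijectively to the boundary geodesics of the metric completion.

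We also give a necessary and sufficient condition for the completeness of the solution of the Minkowski problem, when the curvature function is pinched and Dini continuous. The Dini condition cannot be weakened in this criterion.
\end{abstract}

\maketitle

\section{Introduction}

The hyperboloid is not the only isometric copy of the hyperbolic plane $\Hyp^2$ in Minkowski space $\R^{2,1}$. Other copies were found by Hano and Nomizu \cite{HN}, and it is natural to ask for a description of all of them. Up to a reflection, each one is the graph $S$ of a convex function defined on the whole horizontal plane. Its asymptotic behaviour is recorded by the \emph{support function at infinity}
\[
\varphi(\theta)=\sup_{p\in S}\langle p,\vt\,\rangle,\qquad \vt=(\cos\theta,\sin\theta,1),\quad\theta\in\R/2\pi\mathbb Z .
\]

The Minkowski problem asks for such an entire graph with given $\varphi$ and with intrinsic curvature $K=-\psi\circ G$, where $G:S\to\Hyp^2$ is the Gauss map and $\psi$ is given. It was solved by Li \cite{Li} for smooth $\varphi$, by Guan, Jian and Schoen \cite{GJS} for Lipschitz $\varphi$, by Barbot, B\'eguin and Zeghib \cite{BBZ} in the cocompact case, and by Bonsante and Seppi \cite{BS} for bounded lower semicontinuous $\varphi$. Bonsante, Seppi and Smillie \cite{BSS1} then solved it for all $\psi$ pinched between positive constants and all \emph{admissible} $\varphi$, meaning lower semicontinuous, with values in $\R\cup\{+\infty\}$, and finite at three points at least.

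The solution need not be complete, so these results do not classify the isometric immersions of $\Hyp^2$. In \cite{BS} the immersions \emph{with bounded shape operator} were shown to correspond to the functions $\varphi$ in the Zygmund class, and the characterization of completeness was left as an open problem. To our knowledge, the strongest results on this problem are those of Bonsante, Seppi and Smillie \cite{BSS3}. For $K=-1$ they read as follows, in terms of the quotient $\Delta(h)=(\varphi(\theta+h)-\varphi(\theta))/|h|$ at the points $\theta$ where $\varphi$ is finite.
\begin{itemize}
\item $S$ is complete if, at every such point, $\Delta$ is bounded above along a sequence $h_i\to0$, or $\Delta(h)\le\frac14\log\log(1/|h|)$ on one side of $0$.
\item $S$ is incomplete if, at some such point, $\Delta(h)>\epsilon|h|^{-\delta}$ near $0$ with $\epsilon,\delta>0$, or $\Delta(h)\ge\epsilon\log(1/|h|)$ on one side of $0$ and $\Delta=+\infty$ on the other.
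\end{itemize}
They point out that the classification amounts to closing the gap between these conditions, and mention $\varphi(\theta)=|\theta\log|\theta||$ as an undecided case.

Our main result closes the gap. If $\varphi(\theta)<+\infty$, we set, for every integer $k\ge0$,
\[
m_k(\theta)=\inf_{e^{-k-1}\le|h|\le e^{-k}}\frac{\varphi(\theta+h)-\varphi(\theta)}{|h|}\in\R\cup\{+\infty\}.
\]

\begin{theorem}\label{thm:main}
Let $\varphi$ be admissible and $K<0$. The convex entire surface of constant curvature $K$ with support function at infinity $\varphi$ is complete if and only if
\begin{equation}\label{eq:W}
\sum_{k=0}^\infty\exp\Big(-\sqrt{|K|}\;m_k(\theta)\Big)=+\infty\qquad\text{whenever }\varphi(\theta)<+\infty .
\end{equation}
\end{theorem}

By analogy with Wiener's criterion in potential theory, we say that $\theta$ is \emph{$K$-thin} if $\varphi(\theta)$ is finite and the series converges.

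\begin{cor}\label{cor:class}
Up to precomposition with isometries of $\Hyp^2$ and postcomposition with the reflection in the horizontal plane, smooth isometric immersions $\Hyp^2\to\R^{2,1}$ are in bijection with the admissible functions which have no $(-1)$-thin point.
\end{cor}

Here are some examples. If $\varphi$ is in the Zygmund class, then $m_k(\theta)$ is bounded above, so no point is thin. Suppose next that $\varphi(0)=0$ and that $\varphi$ is smooth away from $0$. If $\varphi(\theta)=|\theta\log|\theta||$ near $0$, then $m_k(0)=k$ for large $k$, and the surface is incomplete for every $K$. If
\[
\varphi(\theta)=c\,|\theta|\log\log(1/|\theta|)\quad\text{near }0,\qquad c>0,
\]
then $m_k(0)=c\log k$ for large $k$, and the surface is complete exactly when $c\sqrt{|K|}\le1$. So the optimal value of the constant $\frac14$ above is $1$. Moreover, complete and incomplete leaves can coexist in the foliation of a domain of dependence by constant curvature surfaces.

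By \cite{BSS2}, an entire surface of constant curvature is isometric to a convex domain bounded by complete geodesics, which we call its \emph{sides}. The series locates them.

\begin{theorem}\label{thm:sides}
The sides of the surface in Theorem \ref{thm:main} are in bijection with the $K$-thin points of $\varphi$. The side corresponding to $\theta$ is approached by points which tend to infinity in $\R^{2,1}$ in the direction $\vt$.
\end{theorem}

We now turn to variable curvature. A smooth function $\psi:\Hyp^2\to[a,b]$, with $0<a\le b<+\infty$, is called \emph{Dini} if $|\psi(p)-\psi(p')|\le\omega(d_{\Hyp^2}(p,p'))$ for a positive increasing concave function $\omega\in C^1(0,\infty)$ such that $\int_0^1\omega(r)\,dr/r<+\infty$. This holds if $\psi$ is H\"older on $\Hyp^2$ or on the closed Klein disc, and if $\psi$ is invariant under a cocompact group. Let
\[
\xi_\theta(t)=(\sinh t\cos\theta,\ \sinh t\sin\theta,\ \cosh t)
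\]
be the diameter pointing to $\theta$. Let $P_\theta(s,t)$ be the bounded solution of the linear problem
\begin{equation}\label{eq:P}
P_{ss}=\psi(\xi_\theta(t))\,(P-P_{tt})\quad\text{for }s>0,\ t\in\R,\qquad P(0,t)=1 .
\end{equation}
We extend it by $P_\theta(s,t)=1$ for $s<0$ and $P_\theta(+\infty,t)=0$. If $\psi\equiv\lambda^2$ with $\lambda>0$, then $P_\theta(s,t)=\min\{1,e^{-\lambda s}\}$.

\begin{theorem}\label{thm:variable}
Let $\psi:\Hyp^2\to[a,b]$ be smooth and Dini. Let $S$ be a convex entire surface of curvature $K<0$, with admissible support function at infinity $\varphi$. Consider the condition
\begin{equation}\label{eq:Wpsi}
\sum_{k=0}^\infty P_\theta(m_k(\theta),k)=+\infty\qquad\text{whenever }\varphi(\theta)<+\infty .
\end{equation}
\begin{itemize}
\item[i)] If $|K|\le\psi\circ G$ and \eqref{eq:Wpsi} holds, then $S$ is complete.
\item[ii)] If $|K|\ge\psi\circ G$ and \eqref{eq:Wpsi} fails, then $S$ is incomplete.
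\end{itemize}
In particular, the solution of the Minkowski problem with data $(\varphi,\psi)$ is complete if and only if \eqref{eq:Wpsi} holds.
\end{theorem}

No continuity estimate is required of $K$ itself. Taking $\psi$ constant, we therefore obtain the optimal conditions on $\varphi$ under an upper or a lower bound for $|K|$.

\subsection*{Ingredients in the proofs}
Two null support planes of $S$ meet along a spacelike line. We cut $S$ by the timelike planes orthogonal to this line, and let $w(x,\cdot)$ be the support function of the section at position $x$. This is a partial Legendre transform, a classical tool for two-dimensional Monge--Amp\`ere equations (see \cite{Sch}). The function $w$ is positive on the whole plane and satisfies
\[
w_{xx}=|K|\,(1-w_x^2)^2\,(w-w_{tt}).
\]
For $K=-1$, the solutions independent of $t$ describe the surfaces of revolution of \cite{HN}.

We first show that completeness is decided by the integral $\int_0^\infty w(0,t)\,dt$. The idea of attaching a null direction to a geodesic of finite length, and of studying completeness one direction at a time, comes from \cite{BSS3}.

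For $K=-1$ and small $w$, the equation is close to $w_{xx}+w_{tt}=w$. The values of $\varphi$ at distance about $e^{-k}$ from $\theta$ act as a source placed near $(\pm m_k,k)$, which contributes about $e^{-m_k}$ to the integral. We make this precise by composing solutions of the linear equation with a convex or a concave function, which produces lower and upper barriers.

\subsection*{Discussions and possible developments}
By \cite{BSS1}, the Gauss map of an entire surface with $K=-1$ is a minimal Lagrangian diffeomorphism onto the interior of the convex hull of $\{\varphi<+\infty\}$. It is thus a minimal Lagrangian diffeomorphism between two copies of $\Hyp^2$ exactly when $\varphi$ is finite on a dense set and has no $(-1)$-thin point.

For a pinched curvature function which is not Dini, Theorem \ref{thm:variable} gives a necessary condition and a sufficient one, but not a characterization. Proposition \ref{prop:dini} shows that the criterion \eqref{eq:Wpsi} can fail for every modulus of continuity which violates the Dini condition. We do not know what should replace it in that generality.

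\subsection*{Organization of the paper}
Section \ref{sec:prel} collects facts on entire surfaces and on a linear elliptic operator. In Section \ref{sec:sections} we introduce $w$ and relate it to completeness. The barriers are constructed in Section \ref{sec:criterion}, where Theorems \ref{thm:main} and \ref{thm:variable} and Corollary \ref{cor:class} are proved. Section \ref{sec:sides} contains the proof of Theorem \ref{thm:sides}, and Appendix \ref{app} deals with the Dini condition.

\section{Preliminaries}\label{sec:prel}

\subsection{Convex entire surfaces}
The Minkowski product is $\langle p,p\rangle=p_1^2+p_2^2-p_3^2$, and $\Hyp^2$ is the set of future unit timelike vectors. A \emph{convex entire surface} is the graph $S$ of a smooth function $f:\R^2\to\R$ with $|Df|<1$ and $D^2f>0$. Such a surface is closed, no two of its points are timelike separated, and every timelike line meets it exactly once. Hence it has the same description in any orthonormal frame whose third vector is future timelike. We write
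\[
\kappa=-K=\frac{\det D^2f}{(1-|Df|^2)^2}>0
\]
for the determinant of the shape operator. As $r\to+\infty$, the quantity $r-f(r\cos\theta,r\sin\theta)$ increases to $\varphi(\theta)$, see \cite[\S2.3]{BS}.

We use two known results about these surfaces.

\begin{theorem}[\cite{BSS1}]\label{thm:exist}
For every admissible $\varphi$ and every smooth $\psi:\Hyp^2\to[a,b]$, with $0<a\le b<+\infty$, there is a unique convex entire surface with support function at infinity $\varphi$ and $\kappa=\psi\circ G$. The support function at infinity of any convex entire surface of constant curvature is admissible.
\end{theorem}

The smoothness of the solution follows from interior regularity for two-dimensional Monge--Amp\`ere equations, as in \cite{BS}.

\begin{theorem}[{\cite[Corollary E]{BSS2}}]\label{thm:straight}
A convex entire surface of curvature $-1$ is isometric to the interior of the convex hull in $\Hyp^2$ of a subset of $\partial_\infty\Hyp^2$.
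\end{theorem}

The next lemma is a form of the estimate on the cosmological time in \cite{BS}. We prove it in the generality that we need.

\begin{lemma}\label{lem:hyp}
Suppose that $\kappa\ge a>0$, and that $\langle p_0,\vt\,\rangle\le\varphi(\theta)$ for all $\theta$. Then $p_0+a^{-1/2}\Hyp^2$ is contained in the epigraph of $f$.
\end{lemma}

\begin{proof}
Let $R>a^{-1/2}$ and $\epsilon>0$, and let $f_0$ be the function whose graph is $p_0+(0,0,\epsilon)+R\Hyp^2$. Then $f_0(r\cos\theta,r\sin\theta)-r+\langle p_0,\vt\,\rangle\to\epsilon$ uniformly in $\theta$. The continuous functions $\theta\mapsto f(r\cos\theta,r\sin\theta)-r+\langle p_0,\vt\,\rangle$ decrease to a nonpositive limit. By compactness of the circle, they are smaller than $\epsilon/2$ for large $r$. So $f<f_0$ outside a compact set.

If $f-f_0$ were positive somewhere, it would have a maximum. There $Df=Df_0$ and $0<D^2f\le D^2f_0$, so that $\kappa\le R^{-2}<a$, which is impossible. Thus $f\le f_0$, and we let $\epsilon\to0$ and $R\to a^{-1/2}$.
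\end{proof}

\subsection{A linear elliptic operator}\label{subsec:linear}
Let $q:\R\to[a,b]$ be smooth, and consider on the $(x,t)$-plane the operator
\[
L=\frac1{q(t)}\,\partial_x^2+\partial_t^2-1 .
\]
In this subsection the positive constants $c,C$ depend only on $a$ and $b$.

The maximum principle holds on every open set: if $u$ is bounded above, $Lu\ge0$, and $u\le0$ on the boundary, then $u\le0$. To see this, subtract a small multiple of the proper supersolution $\cosh(\sqrt a\,x)+\cosh t$.

The operator $L$ is in divergence form and commutes with $\partial_x$. If $u\ge0$ and $Lu=0$ on a disc of radius $1$, then the values of $u$ on the concentric disc of radius $1/2$ are comparable, by the Harnack inequality \cite[Theorem 8.20]{GT}. The derivatives $u_x$ and $u_{xx}$ are also solutions. So Caccioppoli's inequality and the local boundedness of solutions \cite[Theorem 8.17]{GT} give
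\begin{equation}\label{eq:interior}
|u_x|+|u_{xx}|\le Cu\quad\text{at the centre of the disc.}
\end{equation}

On $\{x>0\}$, the function $e^{-\sqrt b\,x}$ is a subsolution and $e^{-\sqrt a\,x}$ is a supersolution. By exhaustion there is a solution $P$ between them, smooth up to the boundary. It is the only bounded solution with $P(0,t)=1$. We extend it as in the introduction.

\begin{lemma}\label{lem:P}
The function $P$ is nonincreasing in its first variable, and:
\begin{itemize}
\item[i)] $e^{-\sqrt b\,s}\le P(s,t)\le e^{-\sqrt a\,s}$ for $s\ge0$;
\item[ii)] $P(s+s',t)\le e^{-\sqrt a\,s'}P(s,t)$ for $s,s'\ge0$;
\item[iii)] $P(p)\le Ce^{C|p-p'|}P(p')$ for all $p,p'\in\R^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Point i) holds by construction. Both sides of ii) are bounded solutions in $(s,t)$, and the inequality holds for $s=0$, so ii) and the monotonicity follow. It suffices to prove iii) for $|p-p'|\le1/2$. If both points lie in $\{s\ge1\}$, it is the Harnack inequality. Otherwise both lie in $\{s\le3/2\}$, where $c\le P\le1$.
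\end{proof}

Let $E\subset\R^2$ be compact and nonempty, and let $E_r$ be its closed $r$-neighbourhood. By mollifying the indicator function of $E_{3/2}$ we get a smooth function $\rho$ with $\mathbf 1_{E_1}\le\rho\le\mathbf 1_{E_2}$ and $|\rho_x|+|\rho_{xx}|\le C$. The \emph{potential} of $E$ is the bounded solution $V$ of $LV=-\rho$ on $\R^2$. It exists by exhaustion, and $0<V\le1$.

\begin{lemma}\label{lem:V}
The potential of $E$ tends to $0$ at infinity. With constants independent of $E$:
\begin{itemize}
\item[i)] $V\ge c$ on $E_3$, and $V\le e^{t+2}$ if $E\subset\{t\ge0\}$;
\item[ii)] $|V_x|+|V_{xx}|\le C_2V$ on $\R^2$, for some $C_2\ge1$;
\item[iii)] $\displaystyle c\iint_{E_1}P(|x|,t)\,dx\,dt\le\int_\R V(0,t)\,dt\le C\iint_{E_2}P(|x|,t)\,dx\,dt$.
\end{itemize}
\end{lemma}

\begin{proof}
Comparison with multiples of $e^{\pm t}$ and $e^{\pm\sqrt a\,x}$ on half-planes shows that $V$ decays exponentially, and gives the upper bound in i). For $p_0\in E$ let $u(p)=e^{-N|p-p_0|^2}-e^{-16N}$. If $N=N(a,b)$ is large, then $Lu\ge0$ for $|p-p_0|\ge1$ and $Lu\ge-C$ for $|p-p_0|\le1$. Hence $V\ge u/C$ on the disc of radius $4$ about $p_0$, which proves i).

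Outside $E_3$, point ii) follows from \eqref{eq:interior}. In particular $V_x$ and $V_{xx}$ are bounded. Since $LV_x=-\rho_x$ and $LV_{xx}=-\rho_{xx}$, the maximum principle bounds them by $C$. By i), this proves ii) on $E_3$.

Green's formula on the half-planes $\{\pm x>0\}$ gives
\[
\iint\rho(x,t)P(|x|,t)\,dx\,dt=\int_\R\frac{-2P_s(0,t)}{q(t)}\,V(0,t)\,dt .
\]
There is no contribution from infinity. Indeed $V$ decays exponentially, while $\nabla P$ is uniformly bounded in $L^2$ on unit squares, by Caccioppoli's inequality for $1-P$. Lemma \ref{lem:P} i) gives $\sqrt a\le-P_s(0,t)\le\sqrt b$, and iii) follows.
\end{proof}

\section{Completeness and plane sections}\label{sec:sections}

Let $S$ be a convex entire surface with admissible $\varphi$, and suppose $\varphi(\theta_0)<+\infty$. Choose $\theta_1\ne\theta_0$ with $\varphi(\theta_1)<+\infty$. Let $n=\vt_0$, and let $n'$ be the multiple of $\vt_1$ with $\langle n,n'\rangle=-2$. Complete $e_2=(n-n')/2$ and $e_3=(n+n')/2$ to an orthonormal basis $e_1,e_2,e_3$. Choose a point $o$ with $\langle o,\vt_i\rangle=\varphi(\theta_i)$ for $i=0,1$, and write $p=o+xe_1+ye_2+ze_3$. We say that this frame is \emph{adapted to $\theta_0$}. By construction,
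\begin{equation}\label{eq:norm}
\inf_S\,(z-y)=\inf_S\,(z+y)=0 .
\end{equation}
The support function of the section of $S$ at position $x$ is, up to sign,
\begin{equation}\label{eq:defw}
w(x,t)=\inf\{z\cosh t-y\sinh t:\ (x,y,z)\in S\}.
\end{equation}
In this section we prove the following.

\begin{prop}\label{prop:integral}
Consider the condition
\begin{equation}\label{eq:F}
\int_0^\infty w(0,t)\,dt<+\infty .\tag{F}
\end{equation}
\begin{itemize}
\item[i)] If \eqref{eq:F} holds in some adapted frame, then $S$ is incomplete.
\item[ii)] If $\kappa$ is bounded and $S$ is incomplete, then there is $\theta_0$ with $\varphi(\theta_0)<+\infty$ such that \eqref{eq:F} holds in every frame adapted to $\theta_0$.
\end{itemize}
\end{prop}

\subsection{The equation of the sections}
Let $\nu(t)=\sinh t\,e_2+\cosh t\,e_3=\frac12(e^tn+e^{-t}n')$, which is a geodesic of $\Hyp^2$. Every future null direction other than those of $n$ and $n'$ is spanned by exactly one of the vectors $\nu(t)\pm e_1$. In this frame the support function at infinity is therefore described by
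\begin{equation}\label{eq:alpha}
\alpha_\pm(t)=\sup_{p\in S}\langle p-o,\nu(t)\pm e_1\rangle=\sup_{x\in\R}\big(\pm x-w(x,t)\big).
\end{equation}

\begin{lemma}\label{lem:w}
The function $w$ is smooth on $\R^2$, and $(x,t)\mapsto o+xe_1+w\nu-w_t\nu'$ is a diffeomorphism onto $S$. We have
\[
|w_t|<w,\qquad|w_x|<1,\qquad w-w_{tt}>0,\qquad w_{xx}>0 .
\]
The induced metric and the Gauss map are
\begin{equation}\label{eq:metric}
(1-w_x^2)\,dx^2+(w\,dt-dw_t)^2,\qquad G=\frac{\nu(t)+w_xe_1}{\sqrt{1-w_x^2}},
\end{equation}
and
\begin{equation}\label{eq:PDE}
w_{xx}=\kappa\,(1-w_x^2)^2\,(w-w_{tt}).
\end{equation}
\end{lemma}

\begin{proof}
Write $S$ as a graph $z=f(x,y)$ in the adapted frame. By \eqref{eq:norm} and $|Df|<1$ we have $f>|y|$. For any $(x',y',z')\in S$, the Lipschitz bound gives $\limsup_{y\to\pm\infty}(f(x,y)\mp y)\le z'\mp y'$. Hence $f(x,y)-|y|\to0$ as $|y|\to\infty$, and $f_y(x,\cdot)$ is a diffeomorphism onto $(-1,1)$.

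The relation $f_y=\tanh t$ thus defines global coordinates $(x,t)$ on $S$, and the infimum in \eqref{eq:defw} is attained at the point with these coordinates. Differentiating, we get
\[
w_x=f_x\cosh t,\qquad w_t=z\sinh t-y\cosh t,\qquad w-w_{tt}=y_t/\cosh t>0 .
\]
This gives the parametrization, the bound $|w_x|<1$, and
\begin{equation}\label{eq:YZ}
z+y=e^t(w-w_t),\qquad z-y=e^{-t}(w+w_t),
\end{equation}
so that $|w_t|<w$. The differential of the parametrization is $(e_1+w_x\nu)\,dx+\nu'\,(w\,dt-dw_t)$, which yields \eqref{eq:metric}. The second fundamental form is
\[
\langle dp,dG\rangle=(1-w_x^2)^{-1/2}\big(w_{xx}\,dx^2+(w-w_{tt})\,dt^2\big).
\]
So $w_{xx}>0$. The determinant of the metric is $(1-w_x^2)(w-w_{tt})^2$, and \eqref{eq:PDE} follows.
\end{proof}

\begin{lemma}\label{lem:harnack}
If $\kappa\le b$, then $w(x,t)\le e^{\pi+\sqrt{2b}\,|x-x'|+|t-t'|}\,w(x',t')$ for all $x,t,x',t'$.
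\end{lemma}

\begin{proof}
Fix $t$ and set $W(x)=\int_{-\pi/2}^{\pi/2}w(x,t+\tau)\cos\tau\,d\tau$. By \eqref{eq:PDE} we have $w_{xx}\le b(w-w_{tt})$. Integrating by parts twice,
\[
W''\le b\big(2W-w(x,t+\pi/2)-w(x,t-\pi/2)\big)\le2bW .
\]
So $u=W'/W$ satisfies $u'\le2b-u^2$ on all of $\R$. This forces $|u|\le\sqrt{2b}$, since otherwise $u$ would blow up in finite time, forwards or backwards. Finally, $|w_t|<w$ gives $e^{-\pi/2}\le W(x)/(2w(x,t))\le e^{\pi/2}$, and also controls the dependence on $t$.
\end{proof}

\subsection{Geodesics of finite length}
The existence of the direction $\theta_0$ in the next lemma is due to \cite{BSS3}. We include a proof, which also gives the monotonicity that we need. Let $Y=z+y$ and $Z=z-y$, so that the Minkowski metric is $dx^2-dY\,dZ$.

\begin{lemma}\label{lem:geod}
Let $\gamma:[0,T)\to S$, with $T<+\infty$, be a unit speed geodesic which leaves every compact set. There is $\theta_0$ with $\varphi(\theta_0)<+\infty$ such that, along $\gamma$ and in every frame adapted to $\theta_0$,
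\[
Y''>0,\qquad Z''>0,\qquad Z'<0,\qquad Y'\to+\infty,\qquad Z\to0,
\]
and $x$ converges.
\end{lemma}

\begin{proof}
The acceleration $\gamma''$ is a positive multiple of $G$. So, for $s<s'$, the vector $v=\gamma'(s')-\gamma'(s)$ is future timelike, and
\[
\langle\gamma'(s),\gamma'(s')\rangle=1-\tfrac12\langle v,v\rangle>0 .
\]
In any frame, the time component of $\gamma'$ is increasing. It tends to $+\infty$, for otherwise $\gamma'$ would be bounded and $\gamma$ would converge in $S$. Hence $\gamma'/\gamma_3'$ accumulates at a null vector $\vt_0$, and $\langle\gamma'(s),\vt_0\rangle\ge0$ for all $s$.

Take any orthonormal frame with $e_2+e_3=\vt_0$ and $e_3$ future timelike. Then $Y'',Z''>0$ and $Z'\le0$. So $Z'$ is negative and bounded, and $Y'=2z'-Z'\to+\infty$. Since $(x')^2+Y'|Z'|=1$, eventually $|x'|\le1$. Thus $x$ converges, $Z$ converges to some $Z_\infty$, and consequently $Y\to+\infty$.

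If some $p\in S$ had $Z(p)<Z_\infty$, then $\gamma(s)-p$ would be timelike for $s$ near $T$, which is impossible. So $Z_\infty=\inf_SZ$. This means that $\varphi(\theta_0)$ is finite, and that $Z_\infty=0$ in an adapted frame.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:integral}]
Assume \eqref{eq:F}. As $|w_t|<w$, both $w(0,t)$ and $w_t(0,t)$ tend to $0$ as $t\to+\infty$. By \eqref{eq:metric}, the divergent curve $\{x=0,\ t\ge0\}$ has length
\[
\int_0^\infty(w-w_{tt})(0,t)\,dt=w_t(0,0)+\int_0^\infty w(0,t)\,dt<+\infty .
\]
This proves i).

If $S$ is incomplete, the Hopf--Rinow theorem provides a geodesic as in Lemma \ref{lem:geod}. Work in a frame adapted to its direction $\theta_0$, and choose $s_0$ with $Y'(s_0)>0$. On $[s_0,T)$ the function $\tau=\frac12\log(Y'/|Z'|)$ increases to $+\infty$. Since $Y'|Z'|\le1$, we have $Y'\le e^{\tau}$ and $|Z'|\le e^{-\tau}$. Given $t\ge\tau(s_0)$, let $s$ be such that $\tau(s)=t$. By \eqref{eq:defw},
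\begin{align*}
2w(x(s),t)&\le e^{-t}Y(s)+e^tZ(s)
=e^{-t}Y(s_0)+\int_{s_0}^se^{-t}Y'\,d\sigma+\int_s^Te^t|Z'|\,d\sigma\\
&\le e^{-t}Y(s_0)+\int_{s_0}^Te^{-|t-\tau(\sigma)|}\,d\sigma .
\end{align*}
The last expression is integrable on $[\tau(s_0),\infty)$, by Fubini's theorem. Since $x(s)$ is bounded, Lemma \ref{lem:harnack} gives $w(0,t)\le Cw(x(s),t)$, and \eqref{eq:F} follows.
\end{proof}

\section{The completeness criterion}\label{sec:criterion}

We now express \eqref{eq:F} in terms of $\varphi$. Fix a smooth Dini function $\psi:\Hyp^2\to[a,b]$ with modulus $\omega$, a point $\theta_0$ with $\varphi(\theta_0)<+\infty$, and a frame adapted to $\theta_0$. We use Subsection \ref{subsec:linear} with $q(t)=\psi(\xi_{\theta_0}(t))$, so that $P=P_{\theta_0}$, and we write $m_k=m_k(\theta_0)$. Constants may depend on all these data and on $S$.

\begin{prop}\label{prop:series}
In this setting:
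\begin{itemize}
\item[i)] if $\kappa\le\psi\circ G$ and \eqref{eq:F} holds, then $\sum_kP(m_k,k)<+\infty$;
\item[ii)] if $\kappa\ge\psi\circ G$ and $\sum_kP(m_k,k)<+\infty$, then \eqref{eq:F} holds.
\end{itemize}
\end{prop}

In Subsection \ref{subsec:reduction} we rewrite the series in the adapted frame and compare \eqref{eq:PDE} with $L$. The two implications are proved in Subsections \ref{subsec:lower} and \ref{subsec:upper}.

\subsection{Reduction to the linear operator}\label{subsec:reduction}
For $k\ge0$ let
\[
\alpha_k=\inf_{t\in[k,k+1]}\min\{\alpha_+(t),\alpha_-(t)\}.
\]
By \eqref{eq:alpha} we have $\alpha_\pm(t)\ge-w(0,t)$, so $\alpha_k>-\infty$. We write $[s]_k=\min\{\max\{s,0\},k\}$. By Lemma \ref{lem:P} i), replacing $s_k$ by $[s_k]_k$ does not affect the convergence of a series $\sum P(s_k,k)$.

\begin{lemma}\label{lem:change}
The series $\sum P(m_k,k)$ converges if and only if $\sum P(\alpha_k,k)$ does.
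\end{lemma}

\begin{proof}
The vector $e_1$ differs from $\pm(-\sin\theta_0,\cos\theta_0,0)$ by a multiple of $n$. Hence, as $t\to+\infty$,
\[
2e^{-t}(\nu(t)\pm e_1)=n\pm2e^{-t}e_1+e^{-2t}n'=(1+O(e^{-t}))\,\vt_\pm(t),
\]
where $\theta_+(t)$ and $\theta_-(t)$ tend to $\theta_0$ from opposite sides, and $|\theta_\pm(t)-\theta_0|=2e^{-t}(1+O(e^{-t}))$. Since $\langle o,\vt\,\rangle=\varphi(\theta_0)+O(|\theta-\theta_0|)$, we obtain
\[
\alpha_\pm(t)=(1+O(e^{-t}))\,\frac{\varphi(\theta_\pm(t))-\varphi(\theta_0)}{|\theta_\pm(t)-\theta_0|}+O(1).
\]
Let $k$ be large. If $e^{-k-1}\le|\theta_\pm(t)-\theta_0|\le e^{-k}$, then $t\in[k,k+2]$. If $t\in[k,k+1]$, then $e^{-k-1}\le|\theta_\pm(t)-\theta_0|\le e^{-k+1}$. As $ke^{-k}$ is bounded, it follows that
\[
[m_k]_k\ge\min\{[\alpha_k]_k,[\alpha_{k+1}]_{k+1}\}-C,\qquad
[\alpha_k]_k\ge\min\{[m_{k-1}]_{k-1},[m_k]_k\}-C .
\]
We conclude by the monotonicity of $P$ and Lemma \ref{lem:P} iii).
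\end{proof}

By concavity, $\omega$ is subadditive, $\omega(Cr)\le C\omega(r)$ for $C\ge1$, and $r\omega(1)\le\omega(r)$ for $r\le1$. Also
\[
r\omega'(r)\le\omega(r)\le J(r):=\int_0^r\frac{\omega(s)}s\,ds .
\]
Define
\[
g(t)=\omega(\min\{1,e^{-t}\}),\qquad h(t)=\frac12\int_\R e^{-|t-\tau|}g(\tau)\,d\tau .
\]
Then $h>0$ and $h-h''=g$. Since $\int_0^\infty g=J(1)$, we have $\int_0^\infty h<+\infty$.

Let $Q=\psi(G)(1-w_x^2)^2$, regarded as a function of $(x,t)$. We claim that there is $C_1$ such that
\begin{equation}\label{eq:coeff}
\Big|\frac1Q-\frac1q\Big|\le C_1\big(\omega(|w_x|)+g(t)\big)\qquad\text{wherever }|w_x|\le\tfrac12 ,
\end{equation}
with $\omega(0)=0$. At such points $9a/16\le Q\le b$, so the claim is clear for $t\le0$. By \eqref{eq:metric}, the distance from $G$ to $\nu(t)$ is $\arctanh|w_x|\le2|w_x|$. Moreover $-\langle\nu(t),\xi_{\theta_0}(t)\rangle=1+O(e^{-2t})$, so the distance from $\nu(t)$ to $\xi_{\theta_0}(t)$ is $O(e^{-t})$. For $t\ge0$ this gives $|Q-q|\le2bw_x^2+\omega(2|w_x|+Ce^{-t})$, and the claim follows.

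Both barriers have the form $v=\Theta(U)$, where $U$ is a multiple of a potential. We will use the identity
\begin{equation}\label{eq:chain}
Lv=\Theta'(U)\,LU+\big(U\Theta'(U)-\Theta(U)\big)+\Theta''(U)\big(U_x^2/q+U_t^2\big).
\end{equation}

\subsection{The lower barrier}\label{subsec:lower}

\begin{proof}[Proof of Proposition \ref{prop:series} i)]
Let $\mathcal K$ be a finite nonempty set of indices $k$ with $\alpha_k<+\infty$. If there is no such set, the series of the $P(\alpha_k,k)$ vanishes. All constants below are independent of $\mathcal K$.

\textit{Step 1.} For $k\in\mathcal K$, choose $t_k\in[k,k+1]$ and a sign such that $\alpha_\pm(t_k)\le\alpha_k+1$. With the same sign, set $x_k=\pm(\max\{\alpha_k,0\}+2)$. Then $w(x_k,t_k)\ge1$ by \eqref{eq:alpha}. Let $E$ be the set of the points $(x_k,t_k)$, and let $V$ be its potential. By Lemma \ref{lem:harnack}, we have $w\ge c_0>0$ on $E_2$.

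The unit discs centred at the points $(x_k,t_k)$ overlap at most four at a time. Hence Lemma \ref{lem:V} i), iii) and Lemma \ref{lem:P} iii) give
\begin{equation}\label{eq:lowV}
\int_0^\infty V(0,t)\,dt\ge c\sum_{k\in\mathcal K}P(\alpha_k,k)-e^2 .
\end{equation}

\textit{Step 2.} Put $C_3=3C_2+2C_2^2$ and $\Lambda=C_1C_3^2$. Fix $\epsilon>0$ so small that
\[
\Lambda J(\epsilon)\le1,\qquad2\epsilon\le c_0,\qquad C_3\epsilon\le\tfrac12,\qquad C_1C_3\epsilon\le1 .
\]
Let $U=\epsilon V$ and $v=\Theta(U)$, where $\Theta(U)=U(1+\Lambda J(U))$. For $0<U\le\epsilon$ we have
\[
U\le\Theta\le2U,\qquad0\le\Theta'\le3,\qquad0\le U\Theta''\le2,\qquad U\Theta'-\Theta=\Lambda U\omega(U).
\]
By Lemma \ref{lem:V} ii), it follows that $|v_x|,|v_{xx}|\le C_3U$. By \eqref{eq:chain},
\begin{equation}\label{eq:sub}
Lv\ge\Lambda U\omega(U)\qquad\text{outside }E_2 .
\end{equation}

\textit{Step 3.} We show that $u=v-w-h\le0$. Suppose not. Since $u<v$ and $v\to0$ at infinity, $u$ has a positive maximum. This lies outside $E_2$, because $v\le c_0\le w$ on $E_2$. At the maximum we have $u_x=0$, $u_{xx}\le0$ and $u-u_{tt}>0$. In particular $|w_x|=|v_x|\le1/2$. Using \eqref{eq:PDE} and $\kappa\le\psi\circ G$, we get
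\[
v-v_{tt}-g>w-w_{tt}\ge\frac{w_{xx}}Q\ge\frac{v_{xx}}Q .
\]
Therefore, by \eqref{eq:coeff},
\[
Lv<v_{xx}\Big(\frac1q-\frac1Q\Big)-g\le C_1C_3U\big(\omega(C_3U)+g\big)-g\le\Lambda U\omega(U).
\]
This contradicts \eqref{eq:sub}.

We have proved that $\epsilon V\le w+h$. By \eqref{eq:F} and \eqref{eq:lowV}, the sums $\sum_{k\in\mathcal K}P(\alpha_k,k)$ are bounded independently of $\mathcal K$. Lemma \ref{lem:change} concludes the proof.
\end{proof}

\subsection{The upper barrier}\label{subsec:upper}

\begin{proof}[Proof of Proposition \ref{prop:series} ii)]
By Lemma \ref{lem:change}, the series $\sum P(\alpha_k,k)$ converges. In particular only finitely many $\alpha_k$ are negative. Thus the numbers $\beta_k=[\alpha_k]_k$ satisfy
\[
\beta_0=0,\qquad0\le\beta_k\le\alpha_k+C,\qquad\sum_kP(\beta_k,k)<+\infty .
\]
Define
\[
\sigma(t)=\min_{k\ge0}\big(\beta_k+(t-k)^2\big),\qquad\Omega=\{(x,t):\ t\ge0,\ |x|\le\sigma(t)\}.
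\]
The function $\sigma$ is continuous, and $\sigma(0)=0$.

\textit{Step 1.} We show that $w$ is bounded on $\Omega$. Let $(x,t)\in\Omega$. If $\tau\in[k,k+1]$ with $k\ge0$, then
\[
|x|\le\beta_k+(t-k)^2\le\alpha_\pm(\tau)+C+(|t-\tau|+1)^2 .
\]
If $\tau\le0$, then $|x|\le t^2\le(t-\tau)^2$ and $\alpha_\pm(\tau)\ge-w(0,\tau)\ge-w(0,0)e^{t-\tau}$. So there is $R>0$, independent of $(x,t)$, such that
\[
|x|-R\cosh(t-\tau)\le\alpha_\pm(\tau)\qquad\text{for all }\tau\in\R .
\]
The point $p_0=o+xe_1+R\nu(t)$ then satisfies $\langle p_0-o,\nu(\tau)\pm e_1\rangle\le\alpha_\pm(\tau)$ for all $\tau$. The products of $p_0-o$ with $n$ and $n'$ are negative. Hence $\langle p_0,\vt\,\rangle\le\varphi(\theta)$ for all $\theta$.

By Lemma \ref{lem:hyp}, the timelike line $s\mapsto o+xe_1+s\nu(t)$ meets $S$ at a parameter $s\le C_0:=R+a^{-1/2}$. By \eqref{eq:defw}, we get $w(x,t)\le C_0$.

\textit{Step 2.} Put $\Lambda=C_1C_2^2$ and $\epsilon=1/(2C_2)$. The function
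\[
v\mapsto v\exp\big(\Lambda J(v)+v/\epsilon\big)
\]
has the increasing derivative $(1+\Lambda\omega(v)+v/\epsilon)\exp(\Lambda J(v)+v/\epsilon)$, so it is a convex diffeomorphism of $(0,\infty)$. Its inverse $\Theta$ is increasing, concave and unbounded, and $\Theta(U)\le U$.

Fix $T>0$, and let $V$ be the potential of $E=\{(\pm\sigma(t),t):0\le t\le T\}$. Let $U=MV$ and $v=\Theta(U)$. By Lemma \ref{lem:V} i), we can choose $M$ independent of $T$ such that $v\ge C_0$ on $E$. The function
\[
r=U\Theta'(U)=\frac v{1+\Lambda\omega(v)+v/\epsilon}
\]
satisfies $r\le\min\{v,\epsilon\}$ and $v-r\ge\Lambda r\omega(r)$. By Lemma \ref{lem:V} ii), the concavity of $\Theta$ and \eqref{eq:chain}, we obtain
\begin{equation}\label{eq:super}
|v_x|\le C_2r\le\tfrac12,\qquad v_{xx}\le C_2r,\qquad Lv\le-\Lambda r\omega(r).
\end{equation}

\textit{Step 3.} We show that $u=w-v-C_1h-C_0e^{t-T}\le0$ on the compact set $\Omega\cap\{t\le T\}$. The boundary of this set is contained in $E\cup\{t=T\}$, so the inequality holds there by Step 1. At a positive interior maximum of $u$ we would have $w_x=v_x$, $w_{xx}\le v_{xx}$ and $u-u_{tt}>0$. Using \eqref{eq:PDE} and $\kappa\ge\psi\circ G$, we get
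\[
v-v_{tt}+C_1g<w-w_{tt}\le\frac{w_{xx}}Q\le\frac{v_{xx}}Q .
\]
In particular $0<v_{xx}\le C_2r\le1/2$. By \eqref{eq:coeff},
\[
Lv>v_{xx}\Big(\frac1q-\frac1Q\Big)+C_1g\ge-C_1C_2r\big(\omega(C_2r)+g\big)+C_1g\ge-\Lambda r\omega(r).
\]
This contradicts \eqref{eq:super}. Hence $u\le0$, and
\begin{equation}\label{eq:up}
\int_0^Tw(0,t)\,dt\le M\int_\R V(0,t)\,dt+C_1\int_0^\infty h(t)\,dt+C_0 .
\end{equation}

\textit{Step 4.} It remains to bound the integral of $V$. Every point of $E$ satisfies $|x|=\beta_k+(t-k)^2$ for some $k$. So every point of $E_2$ satisfies $|x|\ge\beta_k+(t-k)^2/2-6$ for some $k$. By Lemma \ref{lem:V} iii) and Lemma \ref{lem:P} ii), iii),
\begin{align*}
\int_\R V(0,t)\,dt&\le C\sum_k\int_\R\int_{\beta_k+\tau^2/2-6}^\infty P(s,k+\tau)\,ds\,d\tau\\
&\le C\sum_kP(\beta_k,k)\int_\R e^{C|\tau|-\sqrt a\,\tau^2/2}\,d\tau .
\end{align*}
This bound is finite and independent of $T$. Letting $T\to+\infty$ in \eqref{eq:up} proves \eqref{eq:F}.
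\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:variable} and of Corollary \ref{cor:class}}
If $\kappa\le\psi\circ G$ and $S$ is incomplete, then \eqref{eq:F} holds at some $\theta_0$ by Proposition \ref{prop:integral} ii). By Proposition \ref{prop:series} i), condition \eqref{eq:Wpsi} fails at $\theta_0$. If $\kappa\ge\psi\circ G$ and \eqref{eq:Wpsi} fails at $\theta_0$, then \eqref{eq:F} holds by Proposition \ref{prop:series} ii), and $S$ is incomplete by Proposition \ref{prop:integral} i). This proves Theorem \ref{thm:variable}.

Theorem \ref{thm:main} is the case $\psi\equiv|K|$, because a series of nonnegative terms $u_k$ diverges if and only if $\sum\min\{1,u_k\}$ does.

Finally, an isometric immersion of $\Hyp^2$ is an embedding onto an entire graph, since its metric is complete \cite{Mess}. Its shape operator has determinant $1$, so exactly one of the graph and its reflection is convex. Conversely, a complete entire surface of curvature $-1$ is simply connected, hence isometric to $\Hyp^2$. Corollary \ref{cor:class} now follows from Theorems \ref{thm:exist} and \ref{thm:main}.\qed

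\section{The boundary of an incomplete surface}\label{sec:sides}

In this section $S$ has constant curvature $K$. By Theorem \ref{thm:straight} and rescaling, its metric completion $\overline S$ is a closed convex domain in the plane of curvature $K$. The components of $\partial\overline S$ are complete geodesics, the sides of $S$.

\begin{proof}[Proof of Theorem \ref{thm:sides}]
\textit{Step 1.} We attach a side to a $K$-thin point $\theta_0$. Fix a frame adapted to $\theta_0$, in which \eqref{eq:F} holds by Proposition \ref{prop:series}. Convexity in $x$ and Lemma \ref{lem:harnack} give $|w_x(x,t)|\le\max\{w(x-1,t),w(x+1,t)\}\le Cw(x,t)$. Using Lemma \ref{lem:harnack} again, we can define
\[
\ell(x,t)=w_t(x,t)+\int_t^\infty w(x,\tau)\,d\tau,\qquad\eta(x,t)=\int_t^\infty w_x(x,\tau)\,d\tau .
\]
The functions $w,w_x,\ell,\eta$ tend to $0$ as $t\to+\infty$, locally uniformly in $x$. Since $\ell_t=w_{tt}-w<0$, the pair $(x,\ell)$ is a $C^1$ system of coordinates on $S$. Its image, together with the line $\{\ell=0\}$, is a neighbourhood of this line in $\{\ell\ge0\}$. Approaching $(x_0,0)$ means that $x\to x_0$ and $t\to+\infty$. By \eqref{eq:metric}, the induced metric is
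\[
(1-w_x^2)\,dx^2+(d\ell-\eta\,dx)^2 .
\]
It extends continuously to the line $\{\ell=0\}$, where it equals $dx^2+d\ell^2$. So this line is an open subset of $\partial\overline S$, parametrized by arclength by $x\in\R$. It is therefore a whole side.

\textit{Step 2.} Along a sequence of points of $S$ converging to a point of this side, $x$ is bounded and $z-y\to0$, by \eqref{eq:YZ}. The sequence is divergent in $\R^{2,1}$, so $z+y\to+\infty$. Hence it tends to infinity in the direction $\vt_0$. In particular, distinct thin points give distinct sides.

\textit{Step 3.} Given a side, take a geodesic segment from a point of $S$ to a point of that side. Let $\theta_0$ be its direction, as in Lemma \ref{lem:geod}. The proof of Proposition \ref{prop:integral} ii) gives \eqref{eq:F}, so $\theta_0$ is $K$-thin by Proposition \ref{prop:series}. Along the segment, $x$ converges and $z-y\to0$. By \eqref{eq:YZ}, the function $z-y$ is positive and decreasing in $t$, so $t\to+\infty$. The segment therefore ends on the side attached to $\theta_0$.
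\end{proof}

\appendix
\section{Optimality of the Dini condition}\label{app}

We show that the criterion of Theorem \ref{thm:variable} does not extend to any weaker modulus of continuity.

\begin{prop}\label{prop:dini}
Let $\omega:(0,\infty)\to(0,\frac12]$ be smooth, increasing and concave, with $\omega(0^+)=0$ and $\int_0^1\omega(r)\,dr/r=+\infty$. There are a smooth function $\psi:\Hyp^2\to[\frac12,1]$ with modulus of continuity $C\omega$ and an admissible $\varphi$ such that \eqref{eq:Wpsi} fails, although the solution of the Minkowski problem with data $(\varphi,\psi)$ is complete.
\end{prop}

\begin{proof}
We take $\theta_0=\pi/2$, $\theta_1=-\pi/2$ and $\varphi(\theta_0)=\varphi(\theta_1)=0$. The standard frame is then adapted to $\theta_0$, and $\nu=\xi_{\theta_0}$.

\textit{Step 1: the function $\psi$.} For a point of $\Hyp^2$, let $d$ be its distance from the geodesic $\nu$, and let $\nu(t)$ be its nearest point on $\nu$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Set
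\[
\psi=1-\chi(e^td)\,\omega(d).
\]
This function is smooth and equals $1$ along $\nu$, so $P_{\theta_0}(s,t)=\min\{1,e^{-s}\}$. We have $0\le1-\psi\le\omega(d)$ and $|\nabla\psi|\le C(1+\omega(d)/d)$. Consider two points at distance $r\le1$. If one of them has $d\le2r$, the values of $\psi$ differ by at most $\omega(3r)$. Otherwise $d\ge r$ on the segment joining them, and the values differ by at most $C\omega(r)$. So $\psi$ has modulus of continuity $C\omega$.

\textit{Step 2: the function $\varphi$.} Let $F:(-\infty,0]\to(0,\frac12]$ solve $F'=F(1-\omega(F)/8)$ with $F(0)=\frac12$. Then $F/2\le F'\le F$. Using $r\omega'(r)\le\omega(r)$ and $\omega(F)\le2\omega(F')$, we get
\begin{equation}\label{eq:Fsub}
F''\ge F\big(1-\tfrac38\omega(F)\big)\ge F\big(1-\omega(F')\big).
\end{equation}
Moreover $e^sF(-s)=\frac12\exp\big(\frac18\int_{-s}^0\omega(F(x))\,dx\big)\to+\infty$, because the integral is at least $\int_{F(-s)}^{1/2}\omega(r)\,dr/r$.

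For $j\ge1$ choose $s_j\ge1$ with $e^{s_j}F(-s_j)\ge4^j$, and put $N_j=2^{-j}e^{s_j}\ge2^j$. Choose disjoint intervals $I_j=[T_j,T_j+N_j]$ with $e^{T_j}\ge2N_j$. We define $\varphi$ by prescribing $\alpha_-\equiv+\infty$ and
\[
\alpha_+=0\ \text{ on }(-\infty,0],\qquad\alpha_+=s_j-1\ \text{ on }I_j,\qquad\alpha_+=+\infty\ \text{ elsewhere}.
\]
Thus the value of $\varphi$ in the direction of $\nu(t)\pm e_1$ is $\alpha_\pm(t)/\cosh t$. This function is admissible. Since
\[
\sum_ke^{-\alpha_k}\le1+\sum_j(N_j+2)e^{1-s_j}<+\infty,
\]
condition \eqref{eq:Wpsi} fails at $\theta_0$, by Lemma \ref{lem:change}.

\textit{Step 3: completeness.} Let $S$ be the solution given by Theorem \ref{thm:exist}. On the half-strip $\{x\le s_j,\ t\in I_j\}$ consider
\[
u=F(x-s_j)-w-1/N_j-e^{T_j-t}-e^{t-T_j-N_j}.
\]
By \eqref{eq:alpha} we have $w\ge1$ for $x=s_j$. So $u$ is negative on the boundary, and also for $x$ near $-\infty$. At a positive maximum of $u$ we would have $w_x=F'\ge1/(2N_j)\ge e^{-t}$. The Gauss image of that point has $d=\arctanh w_x\ge F'\ge e^{-t}$, so $\kappa\le1-\omega(F')$. Also $w-w_{tt}<F$ there. Hence
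\[
F''\le w_{xx}\le\kappa\,(w-w_{tt})<(1-\omega(F'))F,
\]
which contradicts \eqref{eq:Fsub}. Thus $u\le0$, and
\[
\int_{I_j}w(0,t)\,dt\ge N_jF(-s_j)-3\ge2^j-3 .
\]
So \eqref{eq:F} fails at $\theta_0$.

At any other point $\theta$ where $\varphi$ is finite, $\varphi$ is smooth on one side, so $m_k(\theta)$ is bounded above. As $\kappa\le1$, Proposition \ref{prop:series} i), applied with the constant function $1$, shows that \eqref{eq:F} fails at $\theta$ too. By Proposition \ref{prop:integral} ii), the surface $S$ is complete.
\end{proof}

\end{document}
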